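\documentclass[centertags,oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fol}{{\rm Fol}}
\newcommand{\id}{{\rm id}}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Gc}{\mathscr{G}}
\newcommand{\Mc}{\mathscr{M}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\Yc}{\mathscr{Y}}
\newcommand{\Zc}{\mathscr{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\renewcommand{\P}{\mathbb{P}}

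\title[Stability or minimality]{Singular holomorphic foliations of the projective plane: the generic dichotomy between stability and minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A generic holomorphic foliation of degree $d\geq 2$ on $\P^2$ has a unique harmonic current, whose support is its only minimal set. We prove that every foliation in an open dense subset of the parameter space is of exactly one of two kinds:

$\bullet$ all its leaves are dense, it is ergodic for Lebesgue measure, and it is topologically rigid;

$\bullet$ it is stable: under all small perturbations its minimal set moves holomorphically and the dynamics on this set is unchanged.

This is the counterpart for foliations of the theorems of Ma\~n\'e--Sad--Sullivan and Lyubich on rational maps, and of Sullivan on Kleinian groups. The main tool is a renormalization argument for holonomy germs that have no common domain of definition.
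\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020:} Primary: 37F75, 32S65; Secondary: 37F46, 34M45, 57R30.

\tableofcontents

\section{Introduction}

\subsection{The setting and the main results}

Let $\Fol_d$ be the space of singular holomorphic foliations of degree $d\geq2$ on $\P^2$. It is a Zariski open subset of a projective space of dimension $d^2+4d+2$. We call a foliation {\it admissible} if its singularities are hyperbolic and it has no invariant algebraic curve. By Jouanolou \cite{J} and Lins Neto--Soares \cite{LS}, the interior $\Ac_d$ of the set of admissible foliations is dense in $\Fol_d$.

The ergodic theory of an admissible foliation $\Fc$ is well developed. Forn\ae ss and Sibony \cite{FS} proved that $\Fc$ directs a unique harmonic current $T$ of mass one. Its support $M=M(\Fc)$ lies in the closure of every leaf, and we call it the {\it minimal set}. Nguy\^en \cite{N1} proved that the holonomy cocycle is integrable with respect to $T$, so that $\Fc$ has a Lyapunov exponent, and he showed in \cite{N2} that it equals $-(d+2)/(d-1)$. Deroin, Dupont and Kleptsyn \cite{DDK} deduced that the transverse dimension of $T$ is at most $(d-1)/(d+2)$. These statements read the same for all admissible foliations. They do not say what $M$ is, or how it varies with $\Fc$. In particular the Lyapunov exponent, which detects the bifurcations of rational maps, is constant here.

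The topological dynamics is classical for foliations with an invariant line. By the work of Khudai-Verenov, Ilyashenko, Shcherbakov and Nakai, a generic such foliation has dense leaves off the line and is ergodic and topologically rigid; see \cite{I,IY}. But these foliations form a proper algebraic subset of $\Fol_d$. In $\Fol_d$ itself, two open sets with opposite behaviour are known. Loray and Rebelo \cite{LR} constructed one made of minimal, ergodic and rigid foliations. Alvarez and Deroin \cite{AD} discovered that the Jouanolou foliation of degree $2$ is structurally stable and has no dense leaf, and a recent preprint of Gehlawat \cite{G} extends this to every degree. One is led to the following problem.

\smallskip
\noindent{\bf Question.} {\it What happens in the rest of $\Fol_d$? What can prevent a generic foliation from being minimal, ergodic and rigid?}
\smallskip

We show that stability is the only obstruction. A {\it family} will mean a holomorphic map $b\mapsto\Fc_b$ from a complex manifold $\Lambda$ to $\Fol_d$ with admissible values. We write $E_b$ for the singular set of $\Fc_b$ and $M_b$ for its minimal set. Leaves are always taken in $\P^2\setminus E_b$.

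\begin{definition}\label{D:stable}
A family is {\it stable} at $a\in\Lambda$ if there are a neighbourhood $B$ of $a$ and a continuous map $M_a\times B\to\P^2$, $(x,b)\mapsto h_b(x)$, with $h_a=\id$, such that:
\begin{enumerate}
\item[(i)] $h_b$ is a homeomorphism of $M_a$ onto $M_b$ which sends singular points to singular points and leaves onto leaves;
\item[(ii)] for $x\in M_a\setminus E_a$ the map $b\mapsto h_b(x)$ is transversely holomorphic: if $\pi(y,b)$ is a local holomorphic function that is constant on the plaques of each $\Fc_b$, then $\pi(h_b(x),b)$ is holomorphic in $b$.
\end{enumerate}
A foliation $\Fc\in\Ac_d$ is {\it stable} if the tautological family over $\Ac_d$ is stable at $\Fc$.
\end{definition}

This is the analogue of $J$-stability for rational maps. When $M=\P^2$ it implies structural stability.

A foliation is {\it minimal} if all its leaves are dense. It is {\it ergodic} if every saturated Borel set has zero or full Lebesgue measure. A {\it conjugacy} between two foliations is a homeomorphism of $\P^2$ that matches their singular sets and their leaves. Following Ilyashenko, $\Fc$ is {\it absolutely rigid} if every $\Fc'\in\Fol_d$ that is close enough to $\Fc$, and conjugate to it by a homeomorphism close enough to the identity, is projectively equivalent to $\Fc$.

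\begin{theorem}\label{T:main}
For every $d\geq2$ there are disjoint open sets $\Mc_d,\Sc_d\subset\Ac_d$, whose union is dense in $\Fol_d$, with the following properties.
\begin{enumerate}
\item[1)] Every $\Fc\in\Mc_d$ is minimal, ergodic and absolutely rigid. Moreover, every conjugacy between $\Fc$ and a holomorphic foliation of $\P^2$ is transversely holomorphic or transversely antiholomorphic.
\item[2)] Every $\Fc\in\Sc_d$ is stable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:main}
Let $\Fc$ belong to the open dense set $\Mc_d\cup\Sc_d$.
\begin{enumerate}
\item[1)] If one leaf of $\Fc$ is not dense, then $\Fc$ is stable.
\item[2)] If $\Fc$ is minimal, then so are all nearby foliations. In this case either $\Fc$ is structurally stable, or it is ergodic and absolutely rigid.
\end{enumerate}
\end{corollary}

Both alternatives occur. We will see that a minimal and absolutely rigid foliation is never stable, so $\Mc_d$ is dense in the open set of \cite{LR}. By part 1) of the corollary, $\Sc_d$ is dense in the open sets of \cite{AD,G}.

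The set $\Mc_d$ is defined by the presence of a {\it blender}: finitely many holonomy contractions whose images cover an open piece of a transversal (Definition \ref{D:blender}). The dichotomy holds in every family, in the following more precise form.

\begin{theorem}\label{T:family}
Let $(\Fc_b)_{b\in\Lambda}$ be a family, and let $a$ be a point at which $b\mapsto M_b$ is continuous for the Hausdorff distance. Then the family is stable at $a$, or $a$ is a limit of parameters $b$ for which $\Fc_b$ has a blender. Consequently, the stable parameters and the parameters with a blender form two open sets whose union is dense in $\Lambda$.
\end{theorem}

The models for these statements are the theorems of Ma\~n\'e--Sad--Sullivan \cite{MSS} and Lyubich \cite{L} and, above all, Sullivan's alternative between stability and non-discreteness for families of subgroups of ${\rm PSL}_2(\C)$ \cite{S2}. We know of no earlier result of this kind on a dense subset of $\Fol_d$.

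\begin{remark}
Stability concerns the minimal set. When $M\neq\P^2$ we do not prove that the conjugacies $h_b$ extend to $\P^2$. Nor do we prove that a stable foliation is hyperbolic, or that it has $M\neq\P^2$. The last two questions are analogous to the density of hyperbolicity for rational maps.
\end{remark}

\subsection{Outline of the proofs}

The set $M_a$ contains a leaf with a contracting holonomy map. This leaf persists as a leaf $L_b\subset M_b$ for $b$ near $a$. A {\it collision} is a parameter at which $L_b$ acquires a loop that does not persist. The proof has three steps.

In the first step we show that a blender forces minimality, ergodicity and rigidity. The ingredients are classical: the covering property of Bonatti--D\'iaz \cite{BD} (see \cite{D} for its use in complex dynamics), Sullivan's method of expanding small scales with bounded distortion \cite{S1,Mc}, and the infinitesimal rigidity argument of \cite{I,GM,LR}.

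In the second step we show that a collision is a limit of parameters with a blender. We rescale at the contracting fixed point, as in \cite{I,LR}, while moving the parameter at a matching rate. In the limit the holonomy contains all small translations.

The third step is the main one: at a continuity point of $M_b$, absence of collisions implies stability. For rational maps and Kleinian groups this follows from the $\lambda$-lemma, because the points to be followed are algebraic functions of the parameter. Here a point of $L_b$ at the end of a long path is only a {\it germ} of a function of $b$. Its domain shrinks with the length of the path, and holonomy germs may even have natural boundaries \cite{CDFG}. So neither Montel's theorem nor Zalcman's lemma \cite{Z} applies.

We proceed as follows. Let $\sigma(n)$ be the largest speed, with respect to $b$, of a point at leafwise distance at most $n$ from the base point of $L_b$. When $b$ moves, the length $\ell$ of a leafwise path satisfies
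$$\ell'\leq C\int_0^\ell\sigma(u)\,du.$$
The point is that the right side is an integral, and not $\ell\,\sigma(\ell)$. A growth lemma in the style of Borel then gives, however fast $\sigma$ grows, arbitrarily large $n$ for which paths of length $n$ can be followed during a time comparable to $1/\sigma(n)$. If $\sigma$ is unbounded, some point of $L_b$ therefore sweeps out a transverse disc of definite size while $b$ hardly moves. It must hit a slowly moving point of $L_b$, which is a collision. If $\sigma$ is bounded, the whole leaf can be followed, and then so can its closure $M_b$.

\subsection{Organization of the article}

Section \ref{S:back} contains the background and states the stability criterion (Theorem \ref{T:criterion}). Sections \ref{S:blender} and \ref{S:collision} carry out the first two steps. Section \ref{S:proofs} deduces the main results from the criterion. In Section \ref{S:reduction} the criterion is reduced to a bound on slopes, which is proved in Section \ref{S:estimate}.

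\section{Background}\label{S:back}

\noindent{\bf Notation.} The unit disc is $\D$, and $\D(x,r)$ is the disc of centre $x$ and radius $r$. Lengths in $\P^2$ refer to the Fubini--Study metric.

\subsection{Flow boxes and holonomy}

A foliation of degree $d$ is given by a section $\omega$ of $\Omega^1_{\P^2}(d+2)$ with finite zero set $E$. Equivalently, it is given by a homogeneous $1$-form on $\C^3$, with coefficients of degree $d+1$, that vanishes on the radial field. A singular point is {\it hyperbolic} if a local generating vector field has non-zero eigenvalues there with non-real ratio.

Let $(\Fc_b)$ be a family and let $B_0$ be a small coordinate ball around $a\in\Lambda$. A {\it flow box of the family} is an open set $\U\subset\P^2\times B_0$ with a biholomorphism $(y,\pi,b):\U\to\D\times\D\times B_0$, where $b$ is the parameter, such that the level sets of $(\pi,b)$ are plaques. For $B_0$ small there is one around $(x,a)$ for any given $x\notin E_a$. The transverse coordinates of two flow boxes are locally related by $\tilde\pi=\gamma(\pi,b)$ with $\gamma$ holomorphic.

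A {\it holonomy map} is a finite composition of maps that slide one holomorphic transversal to another along the plaques of a flow box. On a relatively compact part of its domain, a holonomy map $g$ of $\Fc_a$ deforms holomorphically to holonomy maps $g_b$ of $\Fc_b$ for $b$ near $a$.

\subsection{A local model}\label{SS:model}

By Poincar\'e's theorem \cite[Theorem 5.5]{IY}, near $e\in E_a$ there are coordinates, defined beyond the closed unit bidisc, in which $\Fc_a$ is generated by
$$V_a=\lambda_1z_1\frac{\partial}{\partial z_1}+\lambda_2z_2\frac{\partial}{\partial z_2},\qquad {\rm Re}\,\lambda_j>0,\qquad \lambda:=\lambda_2/\lambda_1\notin\R.$$
Let $\B_e$ be the open unit ball of these coordinates. After rescaling, these balls are as small as we wish and have disjoint closures. Put
$$X:=\P^2\setminus\bigcup_{e\in E_a}\B_e.$$
For $b$ near $a$, $\Fc_b$ is generated near $\overline\B_e$ by a field $V_b$ that is holomorphic in $b$. It points outward along $\partial\B_e$, and it satisfies ${\rm Re}\langle V_b(x)-V_b(x'),x-x'\rangle\geq c|x-x'|^2$ on $\overline\B_e$ for some $c>0$. Hence it has a single zero $e_b$ in $\B_e$, and its real flow $\Phi_b^t$ gives a homeomorphism
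\begin{equation}\label{e:collar}
\partial\B_e\times[0,\infty)\to\overline\B_e\setminus\{e_b\},\qquad (x,t)\mapsto\Phi_b^{-t}(x).
\end{equation}
Moreover $\Phi_b^{-t}(x)\to e_b$ as $t\to\infty$, uniformly in $x$ and $b$. So $\P^2\setminus E_b$ deformation retracts onto $X$ along the leaves, which gives the next lemma.

\begin{lemma}\label{L:X}
For $b$ near $a$, $\Fc_b$ is regular on $X$ and transverse to $\partial X$. Every leaf $L$ meets $X$, and $L\cap X$ is dense in $\overline L\cap X$. A path in $L$ with endpoints in $X$ is homotopic in $L$, with fixed endpoints, to a path in $L\cap X$.
\end{lemma}

\subsection{The harmonic current and the minimal set}

We use three known results about an admissible foliation.
\begin{enumerate}
\item[(A)] The closure of any leaf supports a non-zero directed positive harmonic current \cite[Theorem 1.4]{BS}.
\item[(B)] There is only one directed positive harmonic current $T$ of mass one \cite{FS}.
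\item[(C)] A minimal set that contains no singular point contains a leaf with a loop whose holonomy has a multiplier of modulus different from $1$ \cite{BLM}.
\end{enumerate}
The support $M$ of $T$ is saturated, and it is the closure of $M\setminus E$. By (A) and (B) it lies in the closure of every leaf. In particular, every leaf contained in $M$ is dense in $M$.

\begin{lemma}\label{L:lsc}
In a family, the set $O_W:=\{b:M_b\cap W\neq\varnothing\}$ is open for every open set $W\subset\P^2$. The continuity points of $b\mapsto M_b$ are dense.
\end{lemma}

\begin{proof}
Let $a\in O_W$. Every $x\in X$ is joined to $W$ by a leafwise path of $\Fc_a$, and this persists when $x$ and $a$ are perturbed. By compactness of $X$ and Lemma \ref{L:X}, every leaf of $\Fc_b$ meets $W$ for $b$ near $a$. So $O_W$ is open. Now let $W$ run through a countable basis. By Baire's theorem the complement of $\bigcup\partial O_W$ is dense, and it consists of continuity points.
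\end{proof}

\begin{lemma}\label{L:sing}
Suppose that $M$ contains a singular point $e$. In the local model at $e$, $M$ contains a connected piece of leaf in $\{z_1z_2\neq0\}$ that accumulates at both $(1,0)$ and $(0,1)$.
\end{lemma}

\begin{proof}
Suppose that near $e$ the set $M$ is contained in the axes. Then $M$ reduces to a single plaque near some regular point. Every leaf of $M$ is dense in $M$, so the same holds near every point of $M\setminus E$. By the theorems of Remmert--Stein and Chow, $M$ is an invariant algebraic curve, which is excluded.

So $M$ contains a point $(z_1,z_2)\in\D^2$ with $z_1z_2\neq0$. The set of $\zeta$ such that $(z_1e^\zeta,z_2e^{\lambda\zeta})\in\overline\D^2$ is a sector. Along one edge the first coordinate turns around the unit circle and the second tends to $0$. Along the other edge the roles are exchanged.
\end{proof}

The holonomy of the circle $\{|z_1|=1,z_2=0\}$ is $z_2\mapsto e^{2\pi i\lambda}z_2$, and $|e^{2\pi i\lambda}|\neq1$. Together with (C), this shows that $M$ always contains a leaf with a contracting holonomy map.

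We also need to know that $M$ carries no transverse affine structure; compare \cite{C} for Levi-flat hypersurfaces.

\begin{lemma}\label{L:affine}
Let $\Fc$ be admissible, let $\Sigma$ be a transversal disc with a holomorphic coordinate $t$, and let $x\in M\cap\Sigma$. Then some holonomy germ $(\Sigma,x)\to\Sigma$ is not affine in $t$.
\end{lemma}

\begin{proof}
Suppose that all these germs are affine. The orbit of $x$ is dense in $M\cap\Sigma$, so by composition the same holds at every point of $M\cap\Sigma$. Call a germ of first integral at $y\in M\setminus E$ {\it distinguished} if it is a non-constant affine function of $t$ composed with a holonomy from $y$ to $\Sigma$. Such germs exist at every $y$, and any two differ by an affine map. A distinguished germ stays distinguished at nearby points of $M$, and under continuation along leaves.

\smallskip
\noindent{\bf Case 1:} {\it $M$ contains a singular point.} We use Lemma \ref{L:sing}. If $u$ is distinguished at $(1,0)$ and vanishes there, then $u(1,e^{2\pi i\lambda}z_2)$ is a constant multiple of $u(1,z_2)$. Comparing Taylor coefficients shows that $u(1,\cdot)$ is linear. Thus $v=z_2z_1^{-\lambda}$ is distinguished at the points of $M$ near $(1,0)$. Likewise $z_1z_2^{-1/\lambda}$ is distinguished near $(0,1)$. Continuing $v$ along the piece of leaf of Lemma \ref{L:sing}, we find that a branch of $v^{-1/\lambda}$ is an affine function of $v$. This contradicts $\lambda\notin\R$.

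\smallskip
\noindent{\bf Case 2:} {\it $M\cap E=\varnothing$.} Use homogeneous coordinates $Z=(Z_0,Z_1,Z_2)$. For a distinguished $u$ write $\omega=g\,du$, where $g$ does not vanish and is homogeneous of degree $d+2$. At points of the cone over $M$, the form $dg/g=\sum\alpha_jdZ_j$ does not depend on $u$. The $\alpha_j$ are continuous on this cone, holomorphic along the leaves, and homogeneous of degree $-1$. Euler's identity gives $\sum Z_j\alpha_j=d+2$. So for some $j$ the function $\|Z\|\,|\alpha_j(Z)|$ has a positive maximum on the compact set $M$. Near a maximum point its logarithm is strictly subharmonic on the leaf, which is impossible.
\end{proof}

\subsection{Collisions}\label{SS:collision}

Fix a family and a parameter $a$. Choose $p\in M_a\setminus E_a$, a transversal disc $\Sigma$ through $p$, and a holonomy map $f$ of $\Sigma$ that fixes $p$ with multiplier of modulus less than $1/4$. Take the balls $\B_e$ so small that $p$ is interior to $X$.

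For $b$ in a small ball $B_0$ around $a$, the map $f_b$ has a fixed point $p(b)\in\Sigma$ with multiplier $\mu(b)$, where $0<|\mu(b)|<1/4$. It also has a Koenigs coordinate $t$, holomorphic in $b$ and with range containing $\overline\D$, in which
$$p(b)=0,\qquad f_b(t)=\mu(b)t.$$
By Lemma \ref{L:lsc} we may assume that $M_b$ meets $\{|t|<1\}$. Iterating $f_b$ gives $p(b)\in M_b$. So the leaf $L_b$ through $p(b)$ is dense in $M_b$.

\begin{definition}
A parameter $b_0\in B_0$ is a {\it collision} if there is a loop in $L_{b_0}$, based at $p(b_0)$, whose holonomy $g$ satisfies $g_b(p(b))\not\equiv p(b)$ near $b_0$.
\end{definition}

\begin{theorem}[Stability criterion]\label{T:criterion}
Suppose that $b\mapsto M_b$ is continuous at $a$ and that some neighbourhood of $a$ contains no collision. Then the family is stable at $a$.
\end{theorem}

The proof occupies Sections \ref{S:reduction} and \ref{S:estimate}.

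\section{Dynamics in the presence of a blender}\label{S:blender}

\begin{definition}\label{D:blender}
A {\it blender} of an admissible foliation consists of a transversal, identified with a neighbourhood of $\overline\D$, holonomy maps $f_1,\dots,f_N$ of this transversal defined near $\overline\D$, and a non-empty open set $U\Subset\D$, such that
$$M\cap\D\neq\varnothing,\qquad f_i(\overline\D)\subset\D,\qquad\overline U\subset f_1(U)\cup\dots\cup f_N(U).$$
\end{definition}

The last two conditions survive a uniformly small perturbation of the $f_i$, by Rouch\'e's theorem. With Lemma \ref{L:lsc}, this shows that having a blender is an open condition in any family. In this section $\Fc$ is admissible and has a blender.

\subsection{Minimality and ergodicity}

Fix $r<1$ such that $\overline U$ and all $f_i(\overline\D)$ lie in $r\D$. For $x\in U$, the covering condition gives indices $i_n$ and points $x_n\in U$ with $x_0=x$ and $x_{n-1}=f_{i_n}(x_n)$. Put
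$$F_n:=f_{i_1}\circ\dots\circ f_{i_n},\qquad d_n:=|F_n'(x_n)|.$$
Then $F_n$ is univalent on $\D$ and $F_n(x_n)=x$. Each $f_i$ contracts the Poincar\'e metric of $\D$ by at least the factor $r$. This and Koebe's theorem give a constant $C>1$, independent of $x$, such that for $n\geq0$ and $m\geq1$,
\begin{equation}\label{e:koebe}
C^{-m}d_n\leq d_{n+m}\leq Cr^md_n,\qquad\D(x,d_n/C)\subset F_n(r\D)\subset\D(x,Cd_n).
\end{equation}
Koebe's theorem also shows that the maps $(F_n-x)/d_n$ form a normal family with univalent limits. Hence, if $x$ is a Lebesgue point of a bounded measurable function $\nu$ on $\D$, then
\begin{equation}\label{e:leb}
\nu\circ F_n\to\nu(x)\qquad\text{in }L^1_{\rm loc}(\D).
\end{equation}

\begin{proposition}\label{P:min}
The foliation $\Fc$ is minimal and ergodic.
\end{proposition}

\begin{proof}
Take $y\in M\cap\D$. For every $x\in U$ the points $F_n(y)\in M$ tend to $x$. So $U\subset M$. Every leaf accumulates on all of $M$, hence meets $U$, and hence lies in $M$. Thus $M=\P^2$ and every leaf is dense.

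Since every leaf meets $U$, a saturated Borel set $A$ is null if and only if $A\cap U$ has zero area. If $A$ is not null, apply \eqref{e:leb} to $\nu={\bf 1}_A$ at a density point of $A\cap U$. As $\nu\circ F_n=\nu$, the set $A$ has full area in $\D$. So its complement is null.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{P:trans}
A conjugacy $H$ from $\Fc$ to a holomorphic foliation $\Fc'$ of $\P^2$ is transversely holomorphic or transversely antiholomorphic.
\end{proposition}

\begin{proof}
Locally $H$ and $H^{-1}$ send plaques into plaques. So the transverse coordinates of $\Fc'$, composed with $H$, define a second complex structure on $\D$, for which the holonomy maps of $\Fc$ are holomorphic. This simply connected Riemann surface is not $\C$, because $f_1$ has relatively compact image. Let $k:\D\to\D$ be a homeomorphism that uniformizes it, followed by complex conjugation if necessary so that $k$ preserves orientation. By minimality it suffices to prove that $k$ is holomorphic.

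We first show that $k$ is quasiconformal. The maps $\tilde f_i=kf_ik^{-1}$ are univalent on $\D$. For $x\in U$ put $\tilde F_n=kF_nk^{-1}$ and $\tilde d_n=|\tilde F_n'(k(x_n))|$. Since $k(U)\Subset k(r\D)\Subset\D$, we have, after increasing $C$,
$$\tilde d_{n+m}\geq C^{-m}\tilde d_n,\qquad\D(k(x),\tilde d_n/C)\subset k(F_n(r\D))\subset\D(k(x),C\tilde d_n).$$
Fix $m$ with $C^4r^m<1$. Given a small $\varrho>0$, let $n$ be the largest integer with $\varrho<d_n/C$. Then $\varrho\geq d_n/C^2$. By \eqref{e:koebe}, the circle $\partial\D(x,\varrho)$ lies in $F_n(r\D)\setminus F_{n+m}(r\D)$. On this circle the ratio of the maximum to the minimum of $|k-k(x)|$ is therefore at most $C^{m+2}$. By the metric definition of quasiconformality \cite[Ch.~IV, \S4]{LV}, $k$ is quasiconformal on $U$. Since every leaf meets $U$, it is quasiconformal on $\D$.

Its Beltrami coefficient $\nu$ satisfies $\nu=(\nu\circ g)\,\overline{g'}/g'$ for every holonomy map $g$ between open subsets of $\D$. Suppose that $\nu$ is not zero almost everywhere. Then it has a Lebesgue point $x\in U$ with $\nu(x)\neq0$. Let $\Psi$ be a limit of the maps $(F_n-x)/d_n$. Taking $g=F_n$ and using \eqref{e:leb}, we get
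$$\nu=\nu(x)\,\overline{\Psi'}/\Psi'\qquad\text{almost everywhere on }\D.$$
In the coordinate $\Psi$, every holonomy germ then has a real derivative, so it is affine. This contradicts Lemma \ref{L:affine}.
\end{proof}

\begin{proposition}\label{P:rigid}
The foliation $\Fc$ is absolutely rigid.
\end{proposition}

\begin{proof}
Let $(\Fc_b)$, with $b$ near $0$ in a vector space, be a submanifold of $\Fol_d$ through $\Fc_0=\Fc$ whose tangent space is a complement to that of the ${\rm PGL}_3$-orbit. Every foliation near $\Fc$ is the image of some $\Fc_b$, with $b$ small, by a projective map near the identity. If the proposition fails, there are thus $b_j\to0$ with $b_j\neq0$, and conjugacies $H_j$ from $\Fc$ to $\Fc_{b_j}$ that tend uniformly to the identity. By Proposition \ref{P:trans}, $H_j$ is transversely holomorphic for large $j$, because the identity is not a limit of antiholomorphic maps.

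In a flow box of the deformation $(\Fc_b)$, put
$$u_j(x):=\pi(H_j(x),b_j)-\pi(x,0).$$
On any compact set and for large $j$, this is a holomorphic function that is constant on the plaques of $\Fc$. It tends to $0$. In another flow box, with $\tilde\pi=\gamma(\pi,b)$, we have
\begin{equation}\label{e:change}
\tilde u_j=\gamma(\pi+u_j,b_j)-\gamma(\pi,0).
\end{equation}
Fix a closed transversal disc $K$ in one flow box, and let $\delta_j=|b_j|+\sup_K|u_j|$. Every leaf meets the interior of $K$. Applying \eqref{e:change} along finite chains of flow boxes shows that $u_j/\delta_j$ is locally bounded in every flow box. After extraction, $b_j/\delta_j\to v$ and $u_j/\delta_j\to u$ locally uniformly in each box of a countable atlas, with
\begin{equation}\label{e:norm}
|v|+\sup_K|u|=1,\qquad\tilde u=\partial_\pi\gamma\cdot u+\partial_v\gamma.
\end{equation}
Here $\partial_v$ is the derivative at $b=0$ in the direction $v$.

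Let $\omega_b$ define $\Fc_b$, and put $\omega=\omega_0$. In a flow box and an affine chart write $\omega_b=g\,d_x\pi$. By \eqref{e:norm}, the expression $P:=g(\cdot,0)(u-\partial_v\pi)$ does not depend on the box. It defines a section of $\mathcal O(d+2)$ on $\P^2\setminus E$, hence on $\P^2$ by Hartogs' theorem. Since $du\wedge\omega=0$ and $d\omega=(dg/g)\wedge\omega$, we get in affine charts
\begin{equation}\label{e:inf}
\partial_v\omega_b\wedge\omega=-g\,d(P/g)\wedge\omega=P\,d\omega-dP\wedge\omega.
\end{equation}
At a hyperbolic singular point $\omega=0$ and $d\omega\neq0$, so $P$ vanishes on $E$. The zero scheme of $\omega$ is reduced, so there is an exact sequence
$$0\to\mathcal O(1-d)\to T\P^2\xrightarrow{\ \omega\ }\mathcal I_E(d+2)\to0.$$
As $H^1(\P^2,\mathcal O(1-d))=0$, we have $P=\omega(Y)$ for a holomorphic vector field $Y$ on $\P^2$. Cartan's formula gives $\mathcal L_Y\omega\wedge\omega=dP\wedge\omega-P\,d\omega$. By \eqref{e:inf}, $\partial_v\omega_b+\mathcal L_Y\omega$ is proportional to $\omega$. So $v$ is tangent to the ${\rm PGL}_3$-orbit, and therefore $v=0$.

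Now \eqref{e:inf} reads $dP\wedge\omega=P\,d\omega$. If $P\neq0$, this says that the curve $\{P=0\}$ is invariant, which is excluded. So $P=0$ and $u=0$, contradicting \eqref{e:norm}.
\end{proof}

\section{Collisions versus blenders}\label{S:collision}

We keep the notation of Subsection \ref{SS:collision}. The holonomy maps of $\Fc_b$ on $\Sigma$ are written in the Koenigs coordinate of $f_b$.

\begin{proposition}\label{P:collision}
Every collision $b_0$ is a limit of parameters $b$ for which $\Fc_b$ has a blender.
\end{proposition}

\begin{proof}
Let $g_b$ be the holonomy given by the collision. The function $\epsilon(b):=g_b(0)$ vanishes at $b_0$, but not identically. Restrict the family to a disc through $b_0$ on which this zero is isolated. Put $\mu=\mu(b_0)$ and $c=g'_{b_0}(0)\neq0$.

By Lemma \ref{L:affine}, $\Fc_{b_0}$ has a non-affine holonomy map $h$ from a small disc around $0$ into $\D$. Since $h'$ is an open map, there is $\kappa\neq0$ in this disc with $h'(\kappa)\notin\R$. Put $\tau=\kappa/(1-\mu)$. By Hurwitz's theorem there are parameters $b_n\to b_0$ such that
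$$\epsilon(b_n)=\tau\mu_n^n,\qquad\text{where }\mu_n:=\mu(b_n).$$
Then, locally uniformly on $\C$,
\begin{equation}\label{e:resc}
\mu_n^{-n}g_{b_n}(\mu_n^nt)\longrightarrow\tau+ct.
\end{equation}

Let $\Gc$ be the set of univalent maps between open subsets of $\D$ that are locally uniform limits, as $n\to\infty$, of holonomy maps of $\Fc_{b_n}$. It is closed under restriction, composition and inversion. By a diagonal argument it is closed under univalent limits. It contains $h$ and $t\mapsto\mu t$. We say that $\Gc$ contains an affine map $\alpha$ if it contains the restriction of $\alpha$ to $\D\cap\alpha^{-1}(\D)$.

\smallskip
\noindent{\bf Step 1:} {\it $\Gc$ contains the group generated by $t\mapsto\mu t$ and $t\mapsto\tau+ct$.}

Let $\alpha$ be a word in these two maps and their inverses, and let $W_n$ be the same word in $f_{b_n}$ and $g_{b_n}$. By \eqref{e:resc}, $f_{b_n}^{-n}W_nf_{b_n}^n\to\alpha$. On a compact subset of $\D\cap\alpha^{-1}(\D)$ this composition is a holonomy map for large $n$. Indeed, the letters of $W_n$ are applied at points of modulus $O(|\mu_n|^n)$, and the last $n$ factors increase the modulus up to a final value less than $1$.

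\smallskip
\noindent{\bf Step 2:} {\it $\Gc$ contains the restrictions to $\frac12\D$ of all small translations.}

The commutator of the two generators is the translation by $(1-\mu)\tau=\kappa$. By Step 1, $\Gc$ contains the translations by the closed subgroup $\Gamma\subset\C$ generated by the numbers $\mu^j\kappa$, $j\in\Z$. The identity component of $\Gamma$ is a non-zero real subspace that is invariant under multiplication by $\mu$. If $\mu\notin\R$, then $\Gamma=\C$ and we are done.

Suppose that $\mu\in\R$, so that $\Gamma=\R\kappa$. The map $G(t)=h(t+\kappa)$, defined near $0$, belongs to $\Gc$. Hence so do the maps
$$t\mapsto\mu^{-j}G^{-1}\big(G(\mu^jt)+s\mu^j\kappa\big)=t+\frac{s\kappa}{h'(\kappa)}+O(|\mu|^j),$$
for fixed $s\in\R$ and large $j$, where they take values in $\D$. Letting $j\to\infty$, we see that $\Gc$ contains the translations by $\R\kappa/h'(\kappa)$. This line differs from $\R\kappa$, and Step 2 follows by composition.

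\smallskip
\noindent{\bf Step 3:} {\it Construction of the blender.}

Take $r>0$ small and $U=\frac r2\D$. Choose finitely many $v_i\in\overline U$ such that the discs $v_i+\mu U$ cover $\overline U$. The maps $t\mapsto\mu t+v_i$ on $2r\D$ belong to $\Gc$, and they send $r\overline\D$ into $\frac{3r}4\D$. For large $n$, the holonomy maps of $\Fc_{b_n}$ that approximate them satisfy the last two conditions of Definition \ref{D:blender} on the disc $r\D$. This disc contains $p(b_n)\in M_{b_n}$. So $\Fc_{b_n}$ has a blender.
\end{proof}

\section{Proof of the main results modulo the stability criterion}\label{S:proofs}

\noindent{\bf End of the proof of Theorem \ref{T:family}.}
Suppose that $a$ is not a limit of parameters with a blender. By Proposition \ref{P:collision} there is no collision near $a$. By Theorem \ref{T:criterion} the family is stable at $a$.

Having a blender is an open condition. So is stability, since near $b_1\in B$ one may use the maps $h_b\circ h_{b_1}^{-1}$. The union of the two open sets is dense because the continuity points are dense (Lemma \ref{L:lsc}). \hfill$\square$

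\medskip
\noindent{\bf End of the proof of Theorem \ref{T:main}.}
Let $\Mc_d$ be the set of foliations in $\Ac_d$ that have a blender, and let $\Sc_d$ be the set of stable ones. By Theorem \ref{T:family} they are open and their union is dense. Assertion 1) follows from Propositions \ref{P:min}, \ref{P:trans} and \ref{P:rigid}.

Suppose that $\Fc$ is both minimal and stable. Then each $h_b$ is a continuous injection of $\P^2$ into itself, hence a homeomorphism. So all nearby foliations are conjugate to $\Fc$ by homeomorphisms close to the identity. If $\Fc$ were also absolutely rigid, its ${\rm PGL}_3$-orbit would be open. This is impossible since $d^2+4d+2>8$. Thus $\Mc_d\cap\Sc_d=\varnothing$. \hfill$\square$

\medskip
\noindent{\bf End of the proof of Corollary \ref{C:main}.}
A foliation with a non-dense leaf is not in $\Mc_d$, which gives 1). For $\Fc\in\Mc_d$, assertion 2) is part of Theorem \ref{T:main}. For $\Fc\in\Sc_d$ it was proved in the previous paragraph. \hfill$\square$

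\section{Proof of the stability criterion: reduction to a bound on slopes}\label{S:reduction}

From now on we assume the hypotheses of Theorem \ref{T:criterion}. We use coordinates on $\Lambda$ with $a=0$, and we shrink $B_0$ so that it contains no collision.

After shrinking $B_0$ again, we fix finitely many flow boxes of the family over $B_0$, each relatively compact in a larger flow box, and a number $r_0>0$ with the following property. For every $x\in X$, one of the boxes contains the product of the ball of centre $x$ and radius $r_0$ with $B_0$. We choose one such box and call it {\it the box of $x$}.

\subsection{Sheets and their slopes}

A {\it sheet} at $(x,b)$, where $x\notin E_b$, is a germ at $(x,b)$ of a hypersurface of the form $\{\pi=\varphi\}$ in a flow box. Here $\varphi$ is a holomorphic germ at $b$ that depends only on the parameter. We call $\varphi$ the {\it function} of the sheet in this box. A sheet can be transported along a leafwise path, by keeping its function fixed within each flow box. The result depends only on the homotopy class of the path.

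The plaques through the points $p(b')$, for $b'$ near $b$, form a sheet $o(b)$ at $(p(b),b)$. A sheet is {\it marked} if it is a transport of some $o(b)$. In a given flow box, a {\it marked function} is a holomorphic function on an open subset of $B_0$ all of whose germs define marked sheets. The function of a marked sheet is marked near its base parameter, because a chain of flow boxes remains valid for nearby parameters.

\begin{lemma}\label{L:cross}
Two marked sheets at the same point coincide. Two marked functions on a connected open set are identical or nowhere equal. The same holds for two locally uniform limits of marked functions on this set.
\end{lemma}

\begin{proof}
Two paths from $p(b)$ to $x$ form a loop. If $g$ is its holonomy, the loop transports $o(b)$ to the sheet formed by the plaques through the points $g_{b'}(p(b'))$. This is $o(b)$, since $b$ is not a collision. The first assertion follows, and it implies the second. The third follows from Hurwitz's theorem.
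\end{proof}

Let $\Yc$ be the set of all sheets at points of $X\times B_0$, with the usual topology of a space of germs. It is Hausdorff by the identity theorem. It is a smooth manifold with boundary, whose charts are the hypersurfaces $\{\pi=\varphi\}\cap(X\times B_0)$. The projection $\Yc\to B_0$ is a submersion whose fibres are locally plaques. The marked sheets in $\Yc$ form an open set $\Zc$.

Choose a smooth field $\Nc$ of real $2$-planes on $X$ that is transverse to $\Fc_0$, tangent to $\partial X$ along $\partial X$, and tangent to $\Sigma$ along $\Sigma$ near $p$. Such a field exists locally by Lemma \ref{L:X}, and globally by a partition of unity. Shrinking $B_0$, we may assume that it is uniformly transverse to all $\Fc_b$ and that $p(b)$ is holomorphic near $\overline B_0$.

Let $z\in\Yc$ be a sheet at $(x,b)$ and let $v$ be a tangent vector to $B_0$. There is a unique vector $s(z)v\in\Nc_x$ such that $(s(z)v,v)$ is tangent to $z$. We call the real linear map $s(z)$ the {\it slope} of $z$. In a flow box,
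$$s(z)v=(d_x\pi|_{\Nc_x})^{-1}\big(d\varphi(v)-d_b\pi(v)\big).$$
Along a plaque $d\varphi(v)$ is constant, while the other terms are bounded together with their derivatives. Hence there is a constant $C\geq1$, fixed from now on, such that
\begin{equation}\label{e:slope}
|s(z)v|\leq C\big(|v|+|d\varphi(v)|\big),\qquad|\nabla(s(z)v)|\leq C\big(|v|+|s(z)v|\big).
\end{equation}
Here $\nabla$ is the covariant derivative along a unit vector tangent to the leaf.

The vectors $(s(z)v,v)$ define a smooth connection on $\Yc\to B_0$ that is tangent to $\partial\Yc$. So we may speak of {\it horizontal lifts} to $\Yc$ of paths in $B_0$. A priori they exist only for a short time. By the choice of $\Nc$, the section $b\mapsto o(b)$ is horizontal.

\subsection{The growth of leafwise lengths}

For $z\in\Zc$ over $b$, let $\rho(z)$ be the infimum of the lengths of the piecewise smooth leafwise paths in $X$ that transport $o(b)$ to $z$. It is finite by Lemma \ref{L:X}.

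Let $B\Subset B_0$ be the ball of centre $0$ and radius $R\leq1$. The constants $C$ and $r_0$ do not depend on $R$. For $b\in B$, for $z\in\Zc$ over $b$, and for real $n\geq0$, put
\begin{align*}
w(b)&:=R-|b|,& S(z)&:=1+w(b)\|s(z)\|,\\
\sigma(n)&:=\sup\{S(z):\ z\in\Zc\text{ over }B,\ \rho(z)\leq n\},& I(n)&:=\int_0^n\sigma(u)\,du.
\end{align*}
By \eqref{e:slope}, $\log S$ is $C$-Lipschitz along leafwise paths. Also $S(o(b))$ is bounded. So $\sigma(0)<\infty$ and $\sigma(n)\leq\sigma(n+u)\leq e^{Cu}\sigma(n)$ for $u\geq0$. Thus $\sigma$ is finite, continuous and non-decreasing.

\begin{lemma}\label{L:lift}
Let $\beta:[0,t_0]\to B$ be a smooth path with $|\beta'|\leq w(\beta)$. Let $\ell$ be a solution on $[0,t_0]$ of
$$\ell'=C\,I(\ell).$$
Let $z\in\Zc$ lie over $\beta(0)$, with $\rho(z)<\ell(0)$. Then the horizontal lift $z(t)$ of $\beta$ starting at $z$ exists on $[0,t_0]$, stays in $\Zc$, and satisfies $\rho(z(t))\leq\ell(t)$. Its projection to $\P^2$ has speed at most $\sigma(\ell(t))$.
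\end{lemma}

\begin{proof}
We first note that a sequence $z_j\in\Zc$ over $B$, with $\rho(z_j)$ bounded, has a subsequence that converges in $\Yc$. Indeed, by the Arzel\`a--Ascoli theorem we may assume that the parameters converge and that the corresponding paths converge uniformly to a leafwise path in $X$. A chain of flow boxes that covers the limit path also covers the $j$-th path for large $j$. So these $z_j$ are germs of one hypersurface, taken at convergent points.

Now choose a path $\gamma_0$ in the fibre of $\Zc$ over $\beta(0)$, from $o(\beta(0))$ to $z$, of length less than $\ell(0)$. Lift $\beta$ horizontally from every point of $\gamma_0$. As long as all these lifts exist, they give a path $\gamma_t$ in the fibre over $\beta(t)$ that starts at $o(\beta(t))$. So $\gamma_t$ lies in $\Zc$. Let $l(t)$ be its length. The point of $\gamma_t$ at arc length $u$ has $\rho\leq u$, and hence $S\leq\sigma(u)$. The first variation of length and \eqref{e:slope} give
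$$l'(t)\leq\int_{\gamma_t}|\nabla(s\,\beta'(t))|\leq C\int_{\gamma_t}S\leq C\,I(l(t)),$$
where we used $|\beta'|\leq w(\beta)\leq1$. Therefore $l(t)\leq\ell(t)$.

In particular $\rho$ stays bounded along all the lifts. By the first paragraph, each of them has an accumulation point in $\Yc$ at the end of the common interval of existence, so it extends. By compactness of $\gamma_0$ they extend to a common larger interval. Hence they exist on $[0,t_0]$. Finally, the speed of $z(t)$ is $|s\,\beta'|\leq S\leq\sigma(\ell(t))$.
\end{proof}

We can now state the main estimate. It is proved in Section \ref{S:estimate}.

\begin{theorem}\label{T:estimate}
If $R$ is small enough, then $\sigma$ is bounded.
\end{theorem}

\noindent{\bf End of the proof of Theorem \ref{T:criterion}, assuming Theorem \ref{T:estimate}.}
Let $\sigma\leq\sigma_\infty$, and let $B'$ be the ball of radius $R/2$. Since $I(\ell)\leq\sigma_\infty\ell$, the equation of Lemma \ref{L:lift} has global solutions. So every segment in $B$, suitably parametrized, lifts horizontally from every point of $\Zc$ above its origin, and the lift stays in $\Zc$.

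\smallskip
\noindent{\bf Step 1:} {\it Marked functions have a uniform domain.}

Over $\{|b|<3R/4\}$ we have $\|s\|\leq4\sigma_\infty/R$ on $\Zc$. Put $r=\min\{R/4,\ Rr_0/(16\sigma_\infty)\}$. Let $x\in X$, and let $z\in\Zc$ be a sheet at $(x',b)$, with $b\in B'$ and $x'$ within $r_0/2$ of $x$. Along any radius of the ball $B(b,r)$, the lift starting at $z$ moves by at most $r_0/4$ in $\P^2$. So it stays in the box of $x$. In this box, the function of $z$ can therefore be continued along all radii. It extends to a marked function $B(b,r)\to\D$.

\smallskip
\noindent{\bf Step 2:} {\it Passage to the closure.}

Let $\Zc^*\subset\Yc$ be the set of sheets over $B'$ whose function is, near the base parameter, a uniform limit of marked functions. It is open and invariant under leafwise transport. Put
$$\mathcal K:=\{(x,b):\ b\in B',\ x\in M_b\cap X\}.$$
Since $\overline{L_b}=M_b$, every sheet of $\Zc^*$ is based at a point of $\mathcal K$. Conversely, let $(x,b)\in\mathcal K$. By Lemma \ref{L:X}, $x$ is a limit of points of $L_b\cap X$. Step 1 and Montel's theorem give a sheet of $\Zc^*$ at $(x,b)$, whose function $\varphi_{x,b}$ is a limit of marked functions on all of $B(b,r)$. By Lemma \ref{L:cross} it is the only sheet of $\Zc^*$ at $(x,b)$. Uniqueness and Montel's theorem imply that, in a fixed box, $\varphi_{x,b}$ depends continuously on $(x,b)\in\mathcal K$. The bound $\|s\|\leq4\sigma_\infty/R$ passes to $\Zc^*$.

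\smallskip
\noindent{\bf Step 3:} {\it The motion on $X$.}

Take a segment in $B'$ of length less than $r$ that starts at $b$. Its horizontal lift from the sheet of $\Zc^*$ at $(x,b)$ runs in the hypersurface $\{\pi=\varphi_{x,b}\}$ of the box of $x$. So it exists and stays in $\Zc^*$. It solves a differential equation whose coefficients depend continuously on $\varphi_{x,b}$. Hence it depends continuously on $(x,b)\in\mathcal K$ and on the segment. By subdivision, the same holds for all segments in $B'$.

For $x\in M_0\cap X$ and $b\in B'$, lift the segment $[0,b]$ from the sheet at $(x,0)$. Let $(h_b(x),b)$ be the base point of the final sheet. Then $h_b(x)$ is continuous in $(x,b)$. The map $h_b:M_0\cap X\to M_b\cap X$ is a homeomorphism, whose inverse is given by the reversed segment. It preserves each component of $\partial X$. It comes from a diffeomorphism between two fibres of $\Zc^*$, whose components correspond to the sets $L\cap X$ for the leaves $L$ of the minimal sets. So it respects leaves. Finally, the final sheet depends continuously on $b$ in $\Yc$. Locally in $b$ it is thus a germ of one hypersurface $\{\pi=\varphi\}$, and $\pi(h_b(x),b)=\varphi(b)$ is holomorphic.

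\smallskip
\noindent{\bf Step 4:} {\it The motion near the singular points.}

By \eqref{e:collar}, the set $M_b\cap\overline\B_e$ is empty if $M_b\cap\partial\B_e$ is empty. Otherwise it consists of $e_b$ and the backward orbits of $M_b\cap\partial\B_e$. In the second case put
$$h_b(e):=e_b,\qquad h_b(\Phi_0^{-t}(x)):=\Phi_b^{-t}(h_b(x))\quad\text{for }x\in M_0\cap\partial\B_e,\ t\geq0.$$
This extension is continuous in all variables and satisfies condition (i) of Definition \ref{D:stable}. The point $\Phi_b^{-t}(h_b(x))$ is joined to $h_b(x)$ by a leafwise path that depends continuously on $b$. So their transverse coordinates are locally related by a holomorphic map $\gamma(\pi,b)$, and condition (ii) holds as well. \hfill$\square$

\section{Completion of the reduction}\label{S:estimate}

\subsection{A growth lemma}

The following is a variant of Borel's lemma from value distribution theory \cite[Lemma 2.4]{H}. It needs no upper bound on the growth of $\sigma$. Put $m(n):=I(n)/\sigma(n)$.

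\begin{lemma}\label{L:borel}
There are arbitrarily large $n$ such that $\sigma\big(n+\frac14m(n)\big)\leq4\sigma(n)$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for all $n\geq n_0>0$. Since $\sigma$ is continuous, there is an increasing sequence $(n_j)_{j\geq0}$ with
$$\sigma(n_{j+1})=4\sigma(n_j),\qquad n_{j+1}-n_j\leq\tfrac14m(n_j).$$
Then $I(n_{j+1})\leq I(n_j)+\sigma(n_j)m(n_j)=2I(n_j)$, and so $m(n_{j+1})\leq\frac12m(n_j)$. Hence $(n_j)$ is bounded while $\sigma(n_j)\to\infty$. This is absurd.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:estimate}}

Fix constants
$$0<c<\min\Big\{\frac1{32C},\frac{r_0}{16}\Big\},\qquad c_1:=\frac c{4C},\qquad c_2:=\frac{c_1^2}8.$$
They do not depend on $R$.

\smallskip
\noindent{\bf Step 1:} {\it Slow sheets and the choice of $R$.}

Choose $\delta\in(0,r_0)$ such that, for every $x\in X$ and in the box of $x$,
\begin{equation}\label{e:delta}
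|\pi(x,b)-\pi(q,0)|<c_2/2\qquad\text{if }\ {\rm dist}(x,q)<\delta\ \text{ and }\ |b|<\delta.
\end{equation}
Choose a finite set $Q\subset L_0$ that is $\delta/2$-dense in $M_0$, and a marked sheet at $(q,0)$ for each $q\in Q$. In each of our finitely many boxes that contains $(q,0)$, this sheet has a function $\varphi_q$. Take $R<\delta$ so small that:
\begin{enumerate}
\item[(a)] all these $\varphi_q$ are marked functions on $B$, with $|\varphi_q-\varphi_q(0)|<c_2/2$ on $B$;
\item[(b)] for every $b\in B$, $M_b$ lies in the open $\delta/2$-neighbourhood of $M_0$.
\end{enumerate}
Condition (b) is the only place where we use the continuity of $M_b$ at $0$. Suppose, for a contradiction, that $\sigma$ is unbounded for this $R$.

\smallskip
\noindent{\bf Step 2:} {\it A fast sheet.}

By Lemma \ref{L:borel} there is $n>0$ such that, with $A:=\sigma(n)$ and $m:=m(n)$,
$$A>4C,\qquad\sigma(n+m/4)\leq4A.$$
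It follows that $I(n+m/4)\leq2I(n)=2Am$. By the definition of $\sigma(n)$, there are a sheet $z\in\Zc$ at a point $(x,b_1)$, with $b_1\in B$, and a unit vector $v$, such that
$$\rho(z)\leq n,\qquad w(b_1)\,|s(z)v|\geq A/2.$$
Consider the disc of parameters
$$b(\zeta):=b_1+\frac{c\,w(b_1)}A\,\zeta v,\qquad\zeta\in\D.$$
On this disc $w\geq w(b_1)/2$. So each segment from $b_1$ to $b(\zeta)$ can be described with speed at most $w$ in a time $t_0\leq2c/A$.

Let $\ell$ solve $\ell'=C\,I(\ell)$ with $\ell(0)=n+m/8$. While $\ell\leq n+m/4$ we have $\ell'\leq2CAm$. During the time $t_0$ this allows an increase of at most $4Ccm<m/8$. So $\ell$ exists and stays below $n+m/4$ on $[0,t_0]$. By Lemma \ref{L:lift}, every such segment lifts horizontally from $z$ within $\Zc$. The lift moves in $\P^2$ by at most $4At_0\leq8c<r_0/2$, so it stays in the box of $x$.

Thus the function $\varphi$ of $z$ in this box can be continued along all radii of the disc, and all the germs obtained are marked. This gives a holomorphic function
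$$\psi:\D\to\D,\qquad\psi(\zeta):=\varphi(b(\zeta)).$$
By the first inequality in \eqref{e:slope},
$$|\psi'(0)|=\frac cA\,w(b_1)\,|d\varphi(v)|\geq\frac cA\Big(\frac A{2C}-1\Big)\geq c_1.$$
Cauchy's estimates give $|\psi(\zeta)-\psi(0)-\psi'(0)\zeta|\leq2|\zeta|^2$ for $|\zeta|\leq1/2$. Hence
\begin{equation}\label{e:fast}
|\psi(\zeta)-\psi(0)|\geq c_2\qquad\text{for }|\zeta|=c_1/4.
\end{equation}

\smallskip
\noindent{\bf Step 3:} {\it The fast sheet crosses a slow one.}

We have $x\in L_{b_1}\subset M_{b_1}$. By (b), there is $q\in Q$ with ${\rm dist}(x,q)<\delta$. The box of $x$ contains $(q,0)$, and in it $\psi(0)=\pi(x,b_1)$ and $\varphi_q(0)=\pi(q,0)$. So (a) and \eqref{e:delta} give
\begin{equation}\label{e:slow}
|\varphi_q(b(\zeta))-\psi(0)|<c_2\qquad\text{for }\zeta\in\D.
\end{equation}
By \eqref{e:fast}, \eqref{e:slow} and Rouch\'e's theorem, the function $\psi(\zeta)-\varphi_q(b(\zeta))$ has a zero $\zeta_0$ and does not vanish identically. At the parameter $b(\zeta_0)$, the continuation of $\varphi$ and the function $\varphi_q$ therefore define two different marked sheets at the same point. This contradicts Lemma \ref{L:cross}.

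Hence $\sigma$ is bounded. This proves Theorem \ref{T:estimate}, and with it Theorems \ref{T:criterion}, \ref{T:family} and \ref{T:main}. \hfill$\square$

\end{document}
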